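\documentclass[twoside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\te}{\tilde e}
\newcommand{\tf}{\tilde f}
\newcommand{\sR}{{}^*\!R}

\theoremstyle{plain}
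\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{xmpl}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[The full Harish-Chandra branching graph]{The full Harish-Chandra
branching graph of finite classical groups at unitary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20C33, 20C08, 17B37}
\keywords{Harish-Chandra series, cuspidal module, classical group, branching
graph, Iwahori-Hecke algebra, Fock space, crystal graph}

\begin{abstract}
We determine the Harish-Chandra series of every unipotent simple module of a
finite unitary group at every unitary prime~$\ell$, with no bound on~$\ell$.
We do the same for the symplectic and orthogonal groups over fields of odd
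order, at all odd unitary primes. We also give the branching rule for
induction with each cuspidal unipotent module of a general linear factor.
Every component of the resulting graph is the product of a level~$2$ crystal
and of countably many copies of the branching graph of the symmetric groups in
characteristic~$\ell$, and we match the labels explicitly.
\end{abstract}

\maketitle

\section{Introduction}

In \cite[Theorem~5.5]{GH}, Gerber and Hiss considered those components of the
Harish-Chandra branching graph of the finite unitary groups which start at a
cuspidal module of defect~$0$, and identified them, labels included, with
crystal graphs of level~$2$. This is a special case of a conjecture
of~\cite{GHJ}, since proved by Dudas, Varagnolo and Vasserot~\cite{DVV1}. The
analogue in types $B$ and~$C$ is due to the same authors~\cite{DVV2} and to
Dudas and Norton~\cite{DN1}.

The graph in question only records induction from Levi subgroups
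$G_n\times\GL_1(q^\delta)$, and so describes the \emph{weak} Harish-Chandra
series. The Harish-Chandra series proper also involve the cuspidal modules of
$\GL_m(q^\delta)$ for $m=e,e\ell,e\ell^2,\dots$, where $e$ is the order of
$q^\delta$ modulo~$\ell$. For the unitary groups and odd $e\geq3$, the cuspidal
unipotent modules were classified in \cite[Theorem~5.10]{DVV2}.
Norton~\cite{No} then found the cuspidal support of every unipotent module of
$\GU_N(q)$ under the assumption $\ell>N/e$, which excludes all $m>e$. Her paper
leaves open the case of small~$\ell$, and also types $B$ and~$C$, where the
classification of the cuspidal modules was missing as well. The present paper
settles both problems and includes the orthogonal groups of even degree. It
also determines the arrows of the branching graph for every~$m$.

In Section~\ref{symbols} we introduce an abacus which serves all types at once.
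We write each source of the crystal as $\ka+\theta$, where $\ka$ is what we
call a cuspidal symbol and $\theta$ is a partition. This is a version of the
combinatorics of periods and of the $\mathfrak{sl}_\infty$-crystal
\cite{JL,SV,GN}. The key statement is Proposition~\ref{leading}, which
exhibits $\ka+\theta$ as a leading term.

Section~\ref{endo} deals with the endomorphism algebras of induced cuspidal
modules. In Section~\ref{graph} we define the full branching graph and deduce
that it is a product of two graphs, one of which comes from the general linear
groups (Propositions~\ref{star} and~\ref{product}).

In Section~\ref{labels} we match the labels and obtain our main result,
Theorem~\ref{main}. Suppose that the symbol $\la$ lies $r$ steps from the source
$\ka+\theta$. Write the multiplicities of the parts of $\theta$ in base~$\ell$,
and let $\theta^{(j)}$ be the partition formed by the $j$th digits. Then the
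cuspidal support of the simple module $X_\la$ consists of $X_\ka$, of $r$
factors $\GL_1$, and of $|\theta^{(j)}|$ factors $\GL_{e\ell^j}$ for each~$j$.
Induction with the cuspidal module of $\GL_{e\ell^j}$ adds a good node
to~$\theta^{(j)}$. The strategy of playing unitriangularity against a count of
simple modules goes back to Geck, Hiss and Malle~\cite{GHM}, and
unitriangularity is also the main tool of~\cite{No}. We use neither Cherednik
algebras, nor a Heisenberg action, nor the earlier classification of cuspidal
modules.

At linear primes the Harish-Chandra series are known from \cite{GrH}
and~\cite{DD}. For the unitary groups they are thus now known for every
$\ell\nmid q$. The case $\ell\mid q+1$ of these groups was treated
in~\cite{GHM}; we include it, with $\ell=2$ allowed, as the same proof applies.
We do not treat the symplectic and orthogonal groups when $\ell=2$ or $q$ is
even, since the unitriangularity theorem that we use does not apply there.

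\section{Symbols and their crystal}\label{symbols}

\subsection{The abacus}
Let $q$ be a prime power and $\ell\nmid q$ a prime. Let $G_n$, $n\geq0$, be one
of the six series
$$\GU_{2n}(q),\ \ \GU_{2n+1}(q),\ \ \SO_{2n+1}(q),\ \ \Sp_{2n}(q),\ \
\Or^+_{2n}(q),\ \ \Or^-_{2n+2}(q).$$
Put $\delta=2$ for the unitary groups and $\delta=1$ otherwise. We abbreviate
$\GL_m=\GL_m(q^\delta)$ and write $e$ for the order of $q^\delta$
modulo~$\ell$. Throughout, $\ell$ is a \emph{unitary prime} in the following
sense.
\begin{itemize}
\item For the unitary groups, $-q$ has odd order modulo $\ell$. This order
equals~$e$. The cases $e=1$ and $\ell=2$ are allowed.
\item For the other groups, $q$ is odd and $e$ is even (so $\ell$ is odd).
\end{itemize}

Define an abelian group $\Omega$, elements $u,v\in\Omega$ and a homomorphism
$\hgt\colon\Omega\to\Z$, the \emph{height}, by
$$\begin{array}{lllll}
\delta=2:&\Omega=\Z,&u=2,&v=e,&\hgt(x)=x,\\
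\delta=1:&\Omega=\Z\times\Z/2\Z,&u=(1,0),&v=(e/2,1),&\hgt(x,y)=x.
\end{array}$$
In both cases $eu=2v$, and $\Omega/\Z v$ is cyclic of order $e$, generated
by~$u$. The cosets $\Omega_i=iu+\Z v$, $i\in\Z/e\Z$, are the \emph{runners}.
Each runner is totally ordered by height.

For a partition $\alpha$ and $s\in\Z$ put
$\beta_s(\alpha)=\{s+\alpha_t-t+1\mid t\geq1\}$. A \emph{symbol} is a subset of
$\Omega$ of the following form; its elements are called \emph{beads}. For the
unitary groups it is a set $\beta_0(\alpha)$, with $|\alpha|$ even or odd
according to the series. We identify it with~$\alpha$, and its \emph{rank} is
$\lfloor|\alpha|/2\rfloor$. For the other groups it is a set
$$\beta_s(\alpha^1)\times\{0\}\ \cup\ \beta_{s'}(\alpha^2)\times\{1\},$$
of rank $|\alpha^1|+|\alpha^2|+n_s$, where
$$\begin{array}{llll}
\SO_{2n+1},\ \Sp_{2n}:& s\text{ is even},& s'=-1-s,& n_s=s^2+s,\\
\Or^+_{2n}:& s\text{ is even},& s'=-s,& n_s=s^2,\\
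\Or^-_{2n+2}:& s\text{ is odd},& s'=-s,& n_s=s^2-1.
\end{array}$$
These are the conventions of \cite[Section~2]{DN2}. We write $\cF$ for the
$\Q$-vector space with the symbols as an orthonormal basis.

The \emph{core} of a symbol is obtained by sliding all beads down their runners
as far as possible. Let $h_1(\la)\geq h_2(\la)\geq\cdots$ be the heights of the
beads of~$\la$. If $\la,\mu$ are symbols, then $h_t(\la)=h_t(\mu)$ for
large~$t$, and $\sum_t(h_t(\la)-h_t(\mu))$ is $\delta$ times the difference of
the ranks. With $\la_0$ a symbol of rank~$0$, put
$$\ba(\la)=\sum_{t\geq1}(t-1)\bigl(h_t(\la)-h_t(\la_0)\bigr).$$
Finally, for $x\in\Omega$ and $S\subseteq\Omega$ bounded above in height, let
$$N_x(S)=\#\{b\geq0\mid x+bv\in S\}.$$

\subsection{The crystal and its sources}
Suppose that $e>1$, and fix $i$ and a symbol~$\la$. Mark $x\in\Omega_i$ with $+$
if $x\in\la$ and $x+u\notin\la$, and with $-$ if $x\notin\la$ and $x+u\in\la$.
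A sign is changed by moving the bead between $x$ and $x+u$. Let $f_i\la$,
respectively $e_i\la$, be the sum of the symbols obtained by changing one $+$,
respectively one~$-$. This makes $\cF$ a direct sum of Fock spaces of level~$2$
for $\widehat{\mathfrak{sl}}_e$.

Read the signs in order of increasing height, and repeatedly cancel adjacent
pairs $-+$. What remains has the form $+\cdots+-\cdots-$; let $\eps_i(\la)$ be
the number of remaining signs~$-$. The operator $\tf_i$ changes the highest
remaining~$+$, and $\te_i$ changes the lowest remaining~$-$; each is undefined
if there is no such sign. The arrows $\la\to\tf_i\la$ form the \emph{crystal},
in Uglov's realization. The cores of $\la$ and $\tf_i\la$ determine~$i$. If
$e=1$, we agree that the crystal has no arrows. A \emph{source} is a symbol
with no incoming arrow.

The $t$th \emph{layer} $\Pi_t=\Pi_t(\la)$ consists of the $t$th highest bead of
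each runner. If $\Pi,\Pi'$ are sets with exactly one element on each runner, we
write $\Pi\geq\Pi'$, respectively $\Pi>\Pi'$, if this inequality holds on every
runner. Both relations are invariant under translation by~$u$.

\begin{lem}\label{sources}
A symbol is a source if and only if $\Pi_t+u\geq\Pi_t$ for all~$t$.
\end{lem}

\begin{proof}
For $e=1$ both conditions always hold. Let $e>1$. We have $\eps_i(\la)=0$ if
and only if, for every $x\in\Omega_i$, the positions $\geq x$ carry at least as
many signs $+$ as signs~$-$. The difference of these two numbers is
$N_x(\la)-N_{x+u}(\la)$. It is non-negative for all $x\in\Omega_i$ if and only
if, for all~$t$, the $t$th bead of $\Omega_i$ translated by $u$ is at least as
high as the $t$th bead of~$\Omega_{i+1}$.
\end{proof}

Let $\la$ be a source. Then $\Pi_t+au$ increases with $a\in\Z$. For a partition
$\theta$ we therefore have $\Pi_t+\theta_tu>\Pi_{t+1}+\theta_{t+1}u$, so that
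$$\la+\theta:=\bigcup_{t\geq1}(\Pi_t+\theta_tu)$$
is a symbol with layers $\Pi_t+\theta_tu$. It is a source, and its rank exceeds
that of $\la$ by $e|\theta|$. Put
$$g_t(\la)=\max\{a\geq0\mid\Pi_t-au>\Pi_{t+1}\}.$$

\begin{define}
A symbol $\ka$ is \emph{cuspidal} if it is a source and $g_t(\ka)=0$ for
all~$t$.
\end{define}

\begin{lem}\label{decomp}
Every source is of the form $\ka+\theta$ for a unique cuspidal symbol $\ka$ and
a unique partition~$\theta$.
\end{lem}

\begin{proof}
For large $t$ we have $\Pi_{t+1}=\Pi_t-v$. Then $g_t(\la)=0$, as otherwise
$\Pi_t-u\geq\Pi_t$, which is impossible by comparing sums of heights. Moreover,
$g_t(\ka+\theta)=g_t(\ka)+\theta_t-\theta_{t+1}$. So we must take
$\theta_t=\sum_{t'\geq t}g_{t'}(\la)$. The sets $\Pi_t-\theta_tu$ then decrease
strictly, and they are the layers of a cuspidal symbol.
\end{proof}

For $e>1$, the layers of a source are the $e$-periods of~\cite{JL} in other
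coordinates, and $\theta$ is the position in the $\mathfrak{sl}_\infty$-crystal
as described in~\cite{GN}. We shall not need these facts.

\subsection{A leading term}
For $x\in\Omega$ put
$$\Phi_x(\la)=\#\{(a,b)\in\Z^2\mid a\geq1,\ b\geq0,\ x+au+bv\in\la\}.$$
Then
\begin{equation}\label{phi1}
\Phi_{x-u}(\la)=\Phi_x(\la)+N_x(\la),
\end{equation}
so these numbers determine $\la$. Call a finite set $S\subset\la$
\emph{movable} if $S+u$ is disjoint from $\la\setminus S$, and in this case put
$\la^S=(\la\setminus S)\cup(S+u)$. Counting the contribution of each bead gives
\begin{equation}\label{phi2}
\Phi_x(\la^S)=\Phi_x(\la)+N_x(S).
\end{equation}
For symbols of equal rank, write $\mu\preceq\la$ if
$\Phi_x(\mu)\leq\Phi_x(\la)$ for all~$x$. Orders of this kind are familiar from
category $\cO$ for Cherednik algebras, see~\cite{DG}.

\begin{lem}\label{afunction}
If $\mu\prec\la$, then $\ba(\mu)>\ba(\la)$.
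\end{lem}

\begin{proof}
For $z\in\Z$ let $\Psi_z(\la)=\sum_t\max(h_t(\la)-z,0)$. This is the number of
triples $(y,a',b')$ with $y\in\la$, $a'\geq1$, $b'\geq0$ and
$a'+b'=\hgt(y)-z$. Put $d=\hgt(v)$, and write $a'=a\delta-a_0$ and $b'=bd+b_0$
with $0\leq a_0<\delta$ and $0\leq b_0<d$. Setting $x=y-au-bv$ we find
$$\Psi_z(\la)=\sum_{a_0,b_0}\ \sum_{\hgt(x)=z-a_0+b_0}\Phi_x(\la).$$
Hence $\Psi_z(\mu)\leq\Psi_z(\la)$ for all~$z$, with strict inequality for
some~$z$. As $h_1+\dots+h_t=\min_z(\Psi_z+tz)$, all partial sums of the sequence
$(h_t(\la)-h_t(\mu))_t$ are non-negative, and not all of them vanish. They
vanish for large~$t$, because the ranks agree, and they add up to
$\ba(\mu)-\ba(\la)$.
\end{proof}

For $b\geq1$ define an operator on $\cF$ by $A_b\la=\sum_S\la^S$, where $S$ runs
over the movable sets with exactly $b$ beads on each runner. For a partition
$\theta$ with conjugate $\theta'$, put
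$A_\theta=A_{\theta'_1}A_{\theta'_2}\cdots$. We write $\trianglelefteq$ for the
dominance order.

\begin{prp}\label{leading}
Let $\ka$ be a source and $\theta$ a partition. Then $\ka+\theta$ occurs in
$A_\theta\ka$ with a positive coefficient, and every symbol $\mu$ occurring in
$A_\theta\ka$ satisfies $\mu\preceq\ka+\theta$. If $\eta\lhd\theta$, then
$\ka+\eta\prec\ka+\theta$.
\end{prp}

\begin{proof}
Let $\la^S$ be a term of $A_b\la$. Since $N_x(S)\leq\min(b,N_x(\la))$,
equations \eqref{phi1} and~\eqref{phi2} give
$$\Phi_x(\la^S)\leq\min\bigl(\Phi_x(\la)+b,\ \Phi_{x-u}(\la)\bigr).$$
If $\la$ is a source, the union $S$ of its first $b$ layers is movable. For this
$S$ we have $\la^S=\la+(1^b)$, and equality holds for all~$x$. The right-hand
side is a non-decreasing function of the numbers $\Phi_y(\la)$, so we may
iterate. It follows that $\ka+\theta$ occurs in $A_\theta\ka$, and that every
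term $\mu$ satisfies
$$\Phi_x(\mu)\leq\min_{a\geq0}\Bigl(\Phi_{x-au}(\ka)+\sum_{t>a}\theta'_t\Bigr)
=\Phi_x(\ka+\theta).$$
If $\eta\lhd\theta$, then $\sum_{t>a}\eta'_t\leq\sum_{t>a}\theta'_t$ for
all~$a$. Hence $\ka+\eta\preceq\ka+\theta$, and these two symbols have
different layers.
\end{proof}

\section{Endomorphism algebras of induced cuspidal modules}\label{endo}

\subsection{Hom-functors}
Let $k$ be an algebraically closed field of characteristic~$\ell$. The parabolic
subgroups of $G=G_n$ are the stabilizers of flags of totally isotropic
subspaces. Their Levi complements are products of some $G_c$ with groups
$\GL_m$, which we call \emph{linear factors}. We use Harish-Chandra theory as
developed in \cite{GHM} and \cite[Chapters~1--3]{CE}. The axiomatic treatment
of \cite[Chapter~1]{CE} also covers the groups $\Or^\pm_{2n}(q)$, whose
unipotent radicals lie in $\SO^\pm_{2n}(q)$. Here $\GL_1$ counts as a proper
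Levi subgroup of $\Or_2^+(q)$. A simple module is \emph{unipotent} if it lies in
a block containing a unipotent character.

Let $(L,V)$ be a cuspidal pair. For a Levi subgroup $M\geq L$ put
$$Y_M=R_L^M(V),\qquad\cH_M=\End_{kM}(Y_M),\qquad F_M=\Hom_{kM}(Y_M,-).$$
The algebra $\cH_M$ is symmetric. The simple quotients of $Y_M$ are the same as
its simple submodules, and they form the \emph{series} of $(L,V)$ in~$M$. The
functor $F_M$ maps this series bijectively onto the set of simple right
$\cH_M$-modules. By Cabanes' theorem \cite[Theorem~2]{Ca}, it is fully faithful
on the modules which are both a submodule and a quotient of a power of~$Y_M$.
For $M\leq M'$, adjunction gives $F_M\circ\sR_M^{M'}\cong\Res\circ F_{M'}$,
where $\Res$ is restriction from $\cH_{M'}$ to~$\cH_M$. The following is a
variant of \cite[Proposition~3.3]{GH}.

\begin{lem}\label{hom}
Let $L\leq M\leq M'$, and let $S$ and $T$ lie in the series of $(L,V)$ in $M$
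and $M'$, respectively.

{\rm(a)} We have
$\Hom_{kM'}(R_M^{M'}(S),T)\cong\Hom_{\cH_M}(F_M(S),\Res F_{M'}(T))$.

{\rm(b)} Suppose that $\sR_M^{M'}(Y_{M'})$ is a power of $Y_M$ and that
$\Res F_{M'}(T)$ is simple. Then $\sR_M^{M'}(T)$ is simple.
\end{lem}

\begin{proof}
By Mackey's formula, $\sR_M^{M'}(Y_{M'})=Y_M^a\oplus Y'$, where $Y'$ is a sum of
modules induced from cuspidal pairs not conjugate to $(L,V)$ in~$M$. There are
no non-zero homomorphisms between $Y_M$ and $Y'$, in either direction. As $T$ is
the image of an endomorphism of $Y_{M'}$, we get $\sR_M^{M'}(T)=U\oplus U'$,
where $U$ is a submodule and a quotient of $Y_M^a$, and $U'\leq Y'$. Now
$F_M(U')=0$ and $\Hom_{kM}(S,U')=0$. So (a) follows from adjunction and Cabanes'
theorem.

In (b) we have $U'=0$. A simple submodule $S'$ of $U$ satisfies
$0\neq F_M(S')\leq F_M(U)$, whence equality. Thus every map $Y_M\to U$ has its
image in~$S'$, and $U=S'$.
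\end{proof}

\subsection{The general linear groups}
Put $m_j=e\ell^j$ for $j\geq0$, and $\cM=\{1\}\cup\{m_j\mid j\geq0\}$. We
identify the unipotent characters of $\GL_m$ with the Schur functions
$s_\alpha$, $\alpha\vdash m$, so that $s_{(m)}$ is the trivial character.

Let $\theta^{[m]}$ arise from the partition $\theta$ by repeating each part $m$
times. There are unique $\ell$-regular partitions $\theta^{(j)}$, $j\geq0$, such
that $\theta$ is the union of the $(\theta^{(j)})^{[\ell^j]}$. The next result
is due to Dipper, James and Du, see \cite{DJ,DD} and also~\cite{BDK}.

\begin{thm}\label{gl}
{\rm(a)} The unipotent simple $k\GL_m$-modules $D(\alpha)$, $\alpha\vdash m$, can
be labelled such that the unipotent part of the character of the projective
cover of $D(\alpha)$ is $s_\alpha$ plus a combination of the $s_\gamma$ with
$\gamma\lhd\alpha$.

{\rm(b)} The cuspidal ones are the modules $C_m=D(1^m)$ with $m\in\cM$. The
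module $C_{m_j}$ is the reduction of the cuspidal character attached to an
$\ell$-element of degree $m_j$ over $\F_{q^\delta}$.

{\rm(c)} Put $D_\theta=D(\theta^{[e]})$. The series of
$(\prod_j\GL_{m_j}^{n_j},\bigotimes_jC_{m_j}^{\otimes n_j})$ consists of the
$D_\theta$ with $|\theta^{(j)}|=n_j$ for all~$j$. Its endomorphism algebra is
$\bigotimes_jk\fS_{n_j}$, Levi subgroups corresponding to Young subgroups, and
$D_\theta$ corresponds to the simple module $\bigotimes_jD^{\theta^{(j)}}$.
\end{thm}

Write $\theta\to_j\eta$ if $\theta^{(j)}$ is obtained from $\eta^{(j)}$ by
removing a good node, in the sense of Kleshchev~\cite{Kl} for the prime~$\ell$,
and $\theta^{(i)}=\eta^{(i)}$ for $i\neq j$. We denote by $S\circ D$ the module
obtained by Harish-Chandra induction of $S\otimes D$, either from
$\GL_n\times\GL_m$ to $\GL_{n+m}$ or from $G_n\times\GL_m$ to $G_{n+m}$.
Lemma~\ref{hom}(a), Theorem~\ref{gl}(c) and Kleshchev's branching rule give
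\begin{equation}\label{glbranch}
\dim\Hom(D_\theta\circ C_{m_j},D_\eta)=
\begin{cases}1&\text{if }\theta\to_j\eta,\\0&\text{otherwise.}\end{cases}
\end{equation}

\subsection{The classical groups}\label{hecke}
Up to conjugacy, a unipotent cuspidal pair of $G=G_n$ has the form
\begin{equation}\label{pair}
L=G_c\times\GL_1^r\times\prod_j\GL_{m_j}^{n_j},\qquad
V=X\otimes C_1^{\otimes r}\otimes\bigotimes_jC_{m_j}^{\otimes n_j},
\end{equation}
with $X$ cuspidal. If $e=1$, then $m_0=1$ and we agree that $r=0$. The pair
determines $X$, $r$ and the~$n_j$. Its relative Weyl group is
$W=W(B_r)\times\prod_jW(B_{n_j})$, acting by signed permutations on the linear
factors of each size. The inverse image of $W$ in $G$ is the direct product of
$G_c$ and of wreath products of groups $\GL_m.2$ with symmetric groups. Each
$C_m$ extends to $\GL_m.2$, so $V$ extends to this inverse image. We fix such an
extension.

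Fix also an ordering of the linear factors. Call a Levi subgroup $M\geq L$
\emph{adapted} if it arises as follows. Shuffle the linear factors, keeping the
order of those of equal size, put $G_c$ in front, and merge some runs of
consecutive factors. Let $W_M\leq W$ be the relative Weyl group of $L$ in~$M$.

For the unitary groups, the next result is essentially contained in
\cite[Section~4]{GHM} and \cite[Section~5]{DVV2}. We give a proof for all types,
along the lines of \cite{HL80} and~\cite{GHM}.

\begin{prp}\label{wreath}
The algebra $\cH_G$ is an Iwahori-Hecke algebra of $W$, with basis
$(T_w)_{w\in W}$. For adapted $M$, the subalgebra $\cH_M$ is spanned by the
$T_w$ with $w\in W_M$. The tensor factor of $\cH_G$ belonging to $W(B_{n_j})$ is
isomorphic to $(k[x]/(x^2))\wr\fS_{n_j}$, the subalgebra $k\fS_{n_j}$ being
spanned by the $T_w$ with $w\in\fS_{n_j}$.
\end{prp}

\begin{proof}
\emph{Step 1: the braid relations.} Each linear factor acts on two isotropic
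subspaces in duality. Ordering the factors and choosing one subspace for each
gives a flag, and hence a parabolic subgroup with Levi complement~$L$. These
choices $P$ are the chambers of a hyperplane arrangement of type~$B$. Its
hyperplanes are reflecting hyperplanes of~$W$, except for those relating two
factors of different sizes.

Let $U_P$ be the unipotent radical belonging to $P$, and $\epsilon_P$ its
averaging idempotent. The maps
$$J_{P',P}\colon kG\epsilon_P\otimes_{kL}V\to kG\epsilon_{P'}\otimes_{kL}V,
\qquad g\otimes y\mapsto g\epsilon_{P'}\otimes y,$$
are isomorphisms by \cite[Theorem~3.10]{CE}. If no hyperplane separates $P'$
from both $P$ and $P''$, then $U_{P'}=(U_{P'}\cap U_P)(U_{P'}\cap U_{P''})$, and
so
\begin{equation}\label{mult}
J_{P'',P'}J_{P',P}=J_{P'',P}.
\end{equation}
Crossing a wall between factors of sizes $m\neq m'$ and crossing back gives a
map induced from an automorphism of $C_m\circ C_{m'}$. By Mackey's formula this
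is a scalar, and it depends only on $\{m,m'\}$. Fix a square root of each of
these scalars. Divide $J_{P',P}$ by the product of these square roots, taken
over the non-reflecting hyperplanes separating $P$ and~$P'$. By induction along
a minimal gallery from $P'$ to $P''$, equation \eqref{mult} now holds whenever
no \emph{reflecting} hyperplane separates $P'$ from both $P$ and~$P''$.

Let $P$ belong to our fixed ordering. Define $T_w$ as $J_{w^{-1}P,P}$ followed
by $g\otimes y\mapsto g\dot w^{-1}\otimes\dot wy$, where $\dot w$
represents~$w$. The $T_w$ are invertible and are supported on distinct double
cosets. By Mackey's formula they form a basis of~$\cH_G$. By \eqref{mult} we
have $T_wT_{w'}=T_{ww'}$ whenever the lengths add. Also by \eqref{mult}, if $P'$
is a shuffle of $P$ as above, then $J_{P',P}$ carries $T_w$ to the element $T_w$
defined by~$P'$. If $M$ is obtained by merging consecutive factors of $P'$ and
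$w\in W_M$, the latter element is induced from the element $T_w$ of~$\cH_M$.
This proves the assertion on~$\cH_M$.

Every simple reflection $s$ generates $W_M$ for some adapted~$M$. Hence $T_s$
satisfies a quadratic relation, which can be computed in~$M$.

\emph{Step 2: the quadratic relations.} Let $m=m_j$, and let $(K,\cO,k)$ be a
sufficiently large $\ell$-modular system. Let $\rho$ be the cuspidal character
of Theorem~\ref{gl}(b), attached to the $\ell$-element~$z$. If $m=1$ we take $z$
of order~$\ell$.

We use the following observation. Suppose that $T_s$ is defined in the same way
on an induced $\cO$-lattice with character $\chi_1+\chi_2$, where the $\chi_i$
are distinct irreducible characters and $\chi_2(1)=Q\chi_1(1)$. Then $T_s$ has
trace~$0$, since it is supported on a non-trivial double coset. Therefore
\begin{equation}\label{quad}
(T_s-a)(T_s+Qa)=0\quad\text{for some }a\in\cO.
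\end{equation}

If $s$ interchanges two factors $\GL_m$, apply this to $\rho\circ\rho$. Here
$Q=q^{\delta m}\equiv1\pmod\ell$. After rescaling, we thus have $T_s^2=1$
in~$\cH_G$.

Now let $s$ be the sign change of a factor $\GL_m$. We claim that
$(T_s-a)^2=0$ for some $a\in k$. We may assume that $L=G_c\times\GL_m$. The
operator $T_s$ is defined on $X\circ C_m$ for every $kG_c$-module~$X$, and is
natural in~$X$. We prove the claim for all unipotent simple~$X$.

If $G$ is a full orthogonal group, then $m$ is even, and $\dot s$ lies in the
special orthogonal group~$G^\circ$. In this case $X\circ C_m$ is a quotient of
the module induced from $X^\circ\circ C_m$, where $X^\circ$ is a simple submodule
of $X$ restricted to $G_c\cap G^\circ$. This is compatible with~$T_s$, so we may
replace $G$ by~$G^\circ$. Choose a unipotent character $\chi$ of $G_c$ whose
reduction contains~$X$. Then $X\circ C_m$ is a subquotient of the reduction of
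an induced lattice with character $\chi\circ\rho$.

Suppose first that $\ell$ is odd or $m=1$. Put $Q=q^{\delta m/2}$. As $\ell$ is
a unitary prime, we have $Q\equiv-1\pmod\ell$, and thus $z^{Q+1}=1$. It follows
that $\rho$ is $s$-stable, and that the centralizer of $z$ in the dual group is
a non-split Levi subgroup dual to $H=G_c\times\GU_2(Q)$. The Coxeter torus
$\GL_1(Q^2)$ of $\GL_m$ is the maximally split torus of $\GU_2(Q)$. By
transitivity of Lusztig induction,
$$\chi\circ\rho=\pm R_H^G\bigl(\hat z\cdot(\chi\otimes1)\bigr)
\pm R_H^G\bigl(\hat z\cdot(\chi\otimes\mathrm{St})\bigr),$$
where $\hat z$ is the linear character of $H$ defined by~$z$. By Lusztig's
Jordan decomposition \cite[Chapter~8]{CE}, the two terms are irreducible
characters whose degrees have ratio~$Q$. Extend $\rho$ to $\GL_m.2$ and choose a
lattice. Its reduction is our extension of~$C_m$, up to a sign which does not
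affect the claim. Now \eqref{quad} reduces to $(T_s-a)^2=0$.

Suppose finally that $\ell=2$ and $m>1$. Then $G$ is a unitary group and $m$ is
even. Hence $z^{-q}$ is not conjugate to $z$ over $\F_{q^2}$: otherwise the
orbit of $z$ under $y\mapsto y^{-q}$ would have odd length, and this length
would be~$m$. The centralizer of $z$ is therefore dual to
$G_c\times\GL_1(q^{2m})$, and $\chi\circ\rho$ is irreducible. The map
$T_s^2=J_{P,sP}J_{sP,P}$ is also defined on the lattice, where it is a scalar.
Thus $T_s^2=a^2$ for some $a\in k$, and $(T_s-a)^2=0$ as $\ell=2$.

\emph{Step 3.} Let $s_0$ be the sign change and $s_1$ the adjacent transposition
among the simple reflections of $W(B_{n_j})$. Put $x_j=T_{s_0}-a$, so that
$x_j^2=0$. As $T_{s_1}^2=1$, the braid relation for $s_0$ and $s_1$ says that
$x_j$ commutes with $T_{s_1}x_jT_{s_1}$. The element $x_j$ also commutes with the
remaining transpositions. So the tensor factor in question is a quotient of
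$(k[x]/(x^2))\wr\fS_{n_j}$, and the dimensions agree.
\end{proof}

\section{The full branching graph}\label{graph}

\begin{define}
The vertices of the \emph{full Harish-Chandra branching graph} are the
isomorphism classes of unipotent simple $kG_n$-modules, $n\geq0$. For $m\in\cM$,
there is an \emph{arrow of type $m$} from $T$ to $T'$ if $T'$ is a quotient of
$T\circ C_m$.
\end{define}

The arrows of type~$1$ form the graph studied in \cite{GHJ,GH}. Let $T$ have
cuspidal support~\eqref{pair}. We call $T$ \emph{pure} if all $n_j$ are zero,
and \emph{reduced} if $r=0$. So $T$ is cuspidal if and only if it is both pure
and reduced. If $e=1$, every $T$ is reduced. If $e>1$, Mackey's formula shows
that $T$ is reduced if and only if it is weakly cuspidal, that is, killed by
Harish-Chandra restriction to $G_{n-1}\times\GL_1$.

\begin{prp}\label{star}
Let $Z$ be a pure simple module and $\theta$ a partition.

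{\rm(a)} The module $Z\circ D_\theta$ has a simple head, which we denote by
$Z*\theta$. Its cuspidal support arises from that of $Z$ by adjoining
$|\theta^{(j)}|$ copies of $(\GL_{m_j},C_{m_j})$ for each~$j$. Every unipotent
simple module is isomorphic to $Z*\theta$ for a unique pair $(Z,\theta)$.

{\rm(b)} If $Z$ is a cuspidal $kG_c$-module, then the Harish-Chandra restriction
of $Z*\theta$ to $G_c\times\GL_{e|\theta|}$ is $Z\otimes D_\theta$.
\end{prp}

\begin{proof}
Fix $(L,V)$ as in~\eqref{pair}, and consider the adapted Levi subgroup
\begin{equation}\label{levi}
M=G_{c+r}\times\GL_{\sum_jn_jm_j}.
\end{equation}
We have $W_M=W(B_r)\times\prod_j\fS_{n_j}$. By Proposition~\ref{wreath}, the
elements $x_j$ generate a nilpotent ideal of $\cH_G$ which is a complement
to~$\cH_M$. Hence restriction is a bijection from the simple $\cH_G$-modules to
the simple $\cH_M$-modules.

By Theorem~\ref{gl}(c), the series of $(L,V)$ in $M$ consists of the modules
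$Z\otimes D_\theta$, where $Z$ lies in the series of $(G_c\times\GL_1^r,X)$ and
$|\theta^{(j)}|=n_j$ for all~$j$. Every simple quotient of $Z\circ D_\theta$ is a
quotient of~$Y_G$. By Lemma~\ref{hom}(a) there is exactly one of them, it has
multiplicity one in the head, and it is characterized by
\begin{equation}\label{char}
\Res F_G(Z*\theta)\cong F_M(Z\otimes D_\theta).
\end{equation}
This proves (a).

In (b) we have $r=0$. Each conjugate of $(L,V)$ occurring in Mackey's formula for
$\sR_M^G(Y_G)$ has the same classical factor $(G_c,X)$, and has all its linear
factors in the linear factor of~$M$. It is thus conjugate to $(L,V)$ in~$M$.
By Lemma~\ref{hom}(b), the module $\sR_M^G(Z*\theta)$ is simple, and by
adjunction it contains $Z\otimes D_\theta$.
\end{proof}

\begin{prp}\label{product}
Let $Z,Z'$ be pure simple modules and $\theta,\eta$ partitions. For $m\in\cM$,
the space $\Hom((Z*\theta)\circ C_m,Z'*\eta)$ is isomorphic to
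$$\begin{array}{ll}
\Hom(Z,Z')\otimes\Hom(D_\theta\circ C_m,D_\eta)&\text{if }m=m_j\text{ for some }j,\\[2pt]
\Hom(Z\circ C_1,Z')\otimes\Hom(D_\theta,D_\eta)&\text{if }m=1<e.
\end{array}$$
\end{prp}

\begin{proof}
Let $(L,V)$ be the cuspidal support of the $kG_n$-module $T=Z*\theta$. Put
$T'=Z'*\eta$ and $(L',V')=(L\times\GL_m,V\otimes C_m)$. Both sides vanish unless
$T'$ lies in the series of $(L',V')$, so assume that it does. We form all
endomorphism algebras with respect to $(L',V')$, placing the new factor last.

Let $M$ and $M'$ be the Levi subgroups \eqref{levi} belonging to $L$ and~$L'$.
Put $G'=G_{n+m}$, $H=G_n\times\GL_m$ and $M''=M\times\GL_m=H\cap M'$. The
subgroups $H$, $M'$ and $M''$ are adapted. By Step~1 of the proof of
Proposition~\ref{wreath}, all the inclusions between their endomorphism algebras
and $\cH_{G'}$ are given by $T_w\mapsto T_w$. Lemma~\ref{hom}(a) yields
$$\Hom(T\circ C_m,T')\cong\Hom_{\cH_H}\bigl(F_H(T\otimes C_m),F_{G'}(T')\bigr).$$
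The algebra $\cH_H$ is generated by $\cH_{M''}$ and some of the~$x_j$. These
$x_j$ lie in the radicals of both $\cH_H$ and $\cH_{G'}$, so they act as zero on
both modules. We may therefore replace $\cH_H$ by $\cH_{M''}$. By \eqref{char},
applied to $T$ and to $T'$, we obtain
$$\Hom_{\cH_{M''}}\bigl(F_{M''}(Z\otimes D_\theta\otimes C_m),
F_{M'}(Z'\otimes D_\eta)\bigr).$$
By Lemma~\ref{hom}(a) once more, this is
$\Hom_{kM'}(R_{M''}^{M'}(Z\otimes D_\theta\otimes C_m),Z'\otimes D_\eta)$, which
is the space in the statement.
\end{proof}

\section{Matching the labels}\label{labels}

We first state the known results on unipotent characters that we use.

\smallskip
(U1) The unipotent characters of $G_n$ are labelled by the symbols of rank~$n$,
and $\ba(\la)$ is Lusztig's $\ba$-value of the character labelled by~$\la$. We
identify characters with symbols. Within an ordinary Harish-Chandra series,
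induction from $G_n\times\GL_m$ corresponds to induction from
$W(B_{n'})\times\fS_m$ to $W(B_{n'+m})$. See \cite{Lu}, \cite{HL83}, the appendix
of \cite{FS90}, and~\cite{Wa}.

Thus Harish-Chandra induction makes $\cF$ a module over the ring $\Lambda$ of
symmetric functions over~$\Q$. Put $\st_m=s_{(1^m)}$. By Pieri's rule,
$$\st_m\la=\sum_{S\text{ movable},\ |S|=m}\la^S.$$
By the Murnaghan-Nakayama rule, the power sum $p_m$ sends $\la$ to a signed sum
of symbols obtained by moving one bead by~$mu$. If $e\mid m$, this bead stays on
its runner, so that $p_m$ preserves cores.

\smallskip
(U2) Reduction modulo $\ell$ identifies $\cF$ with the $\Q$-span of the classes
of the unipotent simple modules. These modules $X_\la$ are labelled by the
symbols, in such a way that $[X_\la]-\la$ is a combination of symbols $\mu$ of the
same rank with $\ba(\mu)<\ba(\la)$. This is due to Geck~\cite{Ge} for the unitary
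groups, and to Brunat, Dudas and Taylor \cite[Theorem~A]{BDT} for the other
connected groups. It passes from $\SO^\pm_{2n}(q)$ to $\Or^\pm_{2n}(q)$ by
Clifford theory, as $\ell$ is odd.

\smallskip
(U3) Symbols in the same $\ell$-block have the same core \cite{FS82,FS89}. In
particular, all symbols occurring in $[X_\la]$ have the core of~$\la$.

\smallskip
(U4) Let $e>1$. The functor $-\circ C_1$ and its adjoint are direct sums of
functors $\mathsf F_i$ and $\mathsf E_i$, $i\in\Z/e\Z$. These define a
categorical action of $\widehat{\mathfrak{sl}}_e$ and induce $f_i$ and $e_i$
on~$\cF$. This is due to Dudas, Varagnolo and Vasserot \cite{DVV1,DVV2}.

\smallskip
For $\Or^\pm_{2n}(q)$, the action in (U4) is constructed and computed in the
preprint \cite{LSZ} of Li, Shan and Zhang. We use the labelling which comes with
it, as recorded in \cite[Section~2]{DN2}. With this labelling (U3) holds as well:
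the weight categories are sums of blocks, and the weight of a symbol determines
its core. The other types do not depend on~\cite{LSZ}.

\smallskip
The following proposition is \cite[Theorem~B]{DVV1} for the unitary groups and
\cite[Theorem~1.7]{DN1} in types $B$ and~$C$. For the even orthogonal groups it
is anticipated, but not proved, in~\cite{DN2}. We therefore include a proof,
based on the uniqueness argument for perfect bases of~\cite{DVV1}.

\begin{prp}\label{weak}
Let $e>1$. The head of $X_\la\circ C_1$ is the direct sum of the modules
$X_{\tf_i\la}$, taken over those $i$ for which $\tf_i\la$ is defined.
\end{prp}

\begin{proof}
Fix $i$. For a set $I$ of cancelled pairs $-+$ of $\la$, let $\la_I$ arise by
replacing each pair in $I$ by $+-$. Put $b_\la=\sum_I(-1)^{|I|}\la_I$. By
\eqref{phi2} we have $\la\prec\la_I$ for $I\neq\emptyset$. So by
Lemma~\ref{afunction} and (U2),
$$[X_\la]=\sum_\mu c_{\la\mu}b_\mu,$$
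where $c_{\la\la}=1$, and $c_{\la\mu}=0$ unless $\mu=\la$ or $\ba(\mu)<\ba(\la)$.

The symbols obtained from $\la$ by changing signs span a tensor power of the
two-dimensional $\mathfrak{sl}_2$-module, and each cancelled pair contributes an
invariant vector to~$b_\la$. Hence, with $N=\eps_i(\la)$, we have
$e_i^{N+1}b_\la=0$ and $e_i^{(N)}b_\la=b_{\te_i^N\la}$.

On the other hand, let $N$ be maximal with $\mathsf E_i^NX_\la\neq0$. By
\cite[Proposition~5.20]{CR}, the module $\mathsf E_i^{(N)}X_\la$ is simple, say
$X_{\pi(\la)}$, and $\la$ is determined by $N$ and $\pi(\la)$. If $N>0$, then
$\mathsf E_iX_\la$ has a simple socle, whose corresponding invariants are $N-1$
and $\pi(\la)$.

It follows that, in either basis, the kernel of any power of $e_i$ is spanned by
the basis vectors it contains. The matrix $(c_{\la\mu})$ and its inverse have
diagonal entries~$1$, so the two numbers $N$ attached to $\la$ agree. Applying
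$e_i^{(N)}$ we get
$$[X_{\pi(\la)}]=\sum_{\eps_i(\mu)=N}c_{\la\mu}\,b_{\te_i^N\mu}.$$
Consider the finite set of symbols of a given rank with $\eps_i=N$. On this set
$\pi$ and $\te_i^N$ are injective, and the formula shows that they have the same
image. It also shows that $\te_i^N\la=\pi(\la)$ or
$\ba(\te_i^N\la)<\ba(\pi(\la))$. Summing the $\ba$-values, we find
$\pi(\la)=\te_i^N\la$ for all~$\la$. Thus the socle of $\mathsf E_iX_\la$ is
$X_{\te_i\la}$ if $\eps_i(\la)>0$, and is zero otherwise. The assertion follows
by adjunction.
\end{proof}

In particular, for every $e$, the module $X_\la$ is reduced if and only if $\la$
is a source.

Let $\psi_\theta\in\Lambda$ be the unipotent part of the character of the
projective cover of~$D_\theta$. We give $\Lambda$ the scalar product for which
the Schur functions are orthonormal, and view the classes of the unipotent
$k\GL_m$-modules as elements of~$\Lambda$. Then
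$\langle\psi_\theta,[D_\theta]\rangle=1$. For $f\in\Lambda$ of degree~$m$, a
symbol $\ka$ of rank $n-m$ and a unipotent $kG_n$-module~$T$, adjunction gives
\begin{equation}\label{adj}
\langle f\ka,[T]\rangle=
\bigl\langle\ka\otimes f,\ [\sR_{G_{n-m}\times\GL_m}^{G_n}(T)]\bigr\rangle.
\end{equation}
We write $f^\perp$ for the adjoint of an operator~$f$.

\begin{lem}\label{pairing}
Let $\ka$ and $\mu$ be sources and $\theta$ a partition. The number
$\langle\psi_\theta\ka,[X_\mu]\rangle$ is non-zero if $\mu=\ka+\theta$. For
$\mu\neq\ka+\theta$, it is zero unless $\ba(\mu)>\ba(\ka+\theta)$.
\end{lem}

\begin{proof}
Let $\cW\leq\cF$ be spanned by the classes of the reduced simple modules, and let
$T$ be one of these modules. By Mackey's formula, the restriction of $T$ to
$G_{n-m}\times\GL_m$ vanishes unless $e\mid m$. Moreover, in each composition
factor $Z\otimes D$ of this restriction, $Z$ is reduced. By \eqref{adj}, the
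space $\cW$ is therefore stable under all $f^\perp$, $f\in\Lambda$, and it is
killed by $f^\perp$ if $f$ is homogeneous of degree not divisible by~$e$.

Thus $\st_{eb}^\perp$ acts on $\cW$ as a polynomial in
$p_e^\perp,p_{2e}^\perp,\dots$, and these operators preserve cores. By (U3), the
space $\cW$ is graded by cores. Now $\la^S$ has the same core as $\la$ if and
only if $S$ has equally many beads on all runners. So the core-preserving part
of $\st_{eb}$ is~$A_b$, and $\st_{eb}^\perp=A_b^\perp$ on~$\cW$.

The product $\st_{\alpha'_1}\st_{\alpha'_2}\cdots$ equals $s_\alpha$ plus a
combination of the $s_\gamma$ with $\gamma\lhd\alpha$. By Theorem~\ref{gl}(a),
the function $\psi_\theta$ is thus a combination of these products for
$\alpha\trianglelefteq\theta^{[e]}$, with coefficient $1$ at
$\alpha=\theta^{[e]}$. The adjoint of such a product kills $\cW$ unless $e$
divides all~$\alpha'_t$. In the latter case $\alpha=\eta^{[e]}$ for some
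$\eta\trianglelefteq\theta$. Hence there are numbers $c_\eta$ with
$$\langle\psi_\theta\ka,[X_\mu]\rangle=
\Bigl\langle A_\theta\ka+\sum_{\eta\lhd\theta}c_\eta A_\eta\ka,\ [X_\mu]\Bigr\rangle.$$
By Proposition~\ref{leading} and Lemma~\ref{afunction}, the first argument on the
right is a positive multiple of $\ka+\theta$ plus a combination of symbols of
larger $\ba$-value. By (U2), the second is $\mu$ plus a combination of symbols of
smaller $\ba$-value. The result follows.
\end{proof}

\begin{prp}\label{sourcelabels}
The module $X_\ka$ is cuspidal if and only if the symbol $\ka$ is cuspidal. In
this case $X_{\ka+\theta}\cong X_\ka*\theta$ for every partition~$\theta$.
\end{prp}

\begin{proof}
We prove both assertions for the modules of $G_n$, by induction on~$n$. Let
$\cS$ be the set of sources $\ka+\theta$ of rank $n$ with $\ka$ cuspidal and
$\theta\neq\emptyset$. For $\la\in\cS$ the module $X_\la$ is reduced. By
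Lemma~\ref{pairing} and \eqref{adj}, it is not cuspidal.

By Proposition~\ref{star}(a) and induction, the reduced non-cuspidal simple
$kG_n$-modules are the $X_\ka*\theta$ with $\ka+\theta\in\cS$. By
Lemma~\ref{decomp} there are $|\cS|$ of them, so their labels are exactly the
elements of~$\cS$. The remaining sources of rank~$n$ are the cuspidal symbols,
and they must label the cuspidal modules. This is the first assertion.

We also obtain a permutation $\pi$ of $\cS$ with
$X_{\pi(\ka+\theta)}\cong X_\ka*\theta$. By \eqref{adj} and
Proposition~\ref{star}(b),
$$\langle\psi_\theta\ka,[X_\ka*\theta]\rangle
=\langle\ka,[X_\ka]\rangle\,\langle\psi_\theta,[D_\theta]\rangle=1.$$
By Lemma~\ref{pairing}, every $\la\in\cS$ therefore satisfies $\pi(\la)=\la$ or
$\ba(\pi(\la))>\ba(\la)$. Summing over $\cS$ shows that $\pi$ is the identity.
\end{proof}

We can now prove our main result. Recall that $G_n$ is any of the six series of
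Section~\ref{symbols}, and that $\ell$ is an arbitrary unitary prime.

\begin{thm}\label{main}
Let $\la$ be a symbol. Write $\la=\tf_{i_r}\cdots\tf_{i_1}(\ka+\theta)$, where
$\ka$ is a cuspidal symbol, of rank $c$ say, and $\theta$ is a partition. Then
$\nu=\tf_{i_r}\cdots\tf_{i_1}\ka$ is defined, and $(\nu,\theta)$ depends only
on~$\la$; we write $\la=\nu*\theta$. This is a bijection between the symbols and
the pairs consisting of a symbol $\nu$ in the crystal component of a cuspidal
symbol and of a partition~$\theta$. Moreover, the following hold.

{\rm(a)} The module $X_\la$ is the head of $X_\nu\circ D_\theta$. It lies in the
Harish-Chandra series of the cuspidal pair
$$\Bigl(G_c\times\GL_1^r\times\prod_{j\geq0}\GL_{e\ell^j}^{|\theta^{(j)}|},\quad
X_\ka\otimes C_1^{\otimes r}\otimes
\bigotimes_{j\geq0}C_{e\ell^j}^{\otimes|\theta^{(j)}|}\Bigr).$$
In particular, $X_\la$ is cuspidal if and only if $\la$ is a cuspidal symbol.

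{\rm(b)} For every $j\geq0$, the head of $X_\la\circ C_{e\ell^j}$ is
$\bigoplus_{\theta\to_j\eta}X_{\nu*\eta}$.

{\rm(c)} If $e>1$, the head of $X_\la\circ C_1$ is
$\bigoplus_iX_{(\tf_i\nu)*\theta}$, the sum being over those $i$ for which
$\tf_i\nu$ is defined, and $(\tf_i\nu)*\theta=\tf_i\la$.
\end{thm}

\begin{proof}
By Propositions \ref{weak} and~\ref{sourcelabels}, the pure simple modules are
the $X_\nu$ with $\nu$ in the crystal component of a cuspidal symbol~$\ka$. If
$\nu$ lies $r$ steps from~$\ka$, then $X_\nu$ belongs to the series of
$(G_c\times\GL_1^r,X_\ka)$. For such $\nu$, let us \emph{define} the symbol
$\nu*\theta$ by $X_{\nu*\theta}\cong X_\nu*\theta$. By Proposition~\ref{star}(a),
this is a bijection from the pairs $(\nu,\theta)$ to the symbols, and (a) holds
for it. Assertion (b) follows from Proposition~\ref{product} and
\eqref{glbranch}. Also, $\ka*\theta=\ka+\theta$ by
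Proposition~\ref{sourcelabels}. If $e=1$, this completes the proof.

Let $e>1$. By Mackey's formula, the restriction of $D_\theta$ to
$\GL_m\times\GL_{e|\theta|-m}$ vanishes unless $e\mid m$. So $[D_\theta]$ is
killed by $p_m^\perp$ for $e\nmid m$, and is a polynomial in $p_e,p_{2e},\dots$.
Hence all symbols in $[X_\nu\circ D_\theta]=[D_\theta]\cdot[X_\nu]$ have the core
of~$\nu$. By (U3), the symbols $\nu*\theta$ and $\nu$ have the same core.

By Propositions \ref{product} and~\ref{weak}, the arrows of the crystal starting
at $\nu*\theta$ are exactly the arrows $\nu*\theta\to\nu'*\theta$, where
$\nu\to\nu'$ is an arrow. The colour of an arrow is determined by the cores of
its ends. Hence $\tf_i(\nu*\theta)$ is defined if and only if $\tf_i\nu$ is, and
then it equals $(\tf_i\nu)*\theta$. This proves (c). Starting from
$\ka*\theta=\ka+\theta$, it also shows that $\nu*\theta$ is computed as in the
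statement.
\end{proof}

\begin{cor}\label{consequences}
{\rm(a)} The connected components of the full Harish-Chandra branching graph
correspond to the cuspidal symbols. The component of $\ka$ is the Cartesian
product of the crystal component of $\ka$ and of one copy of the branching graph
of $k\fS_n$, $n\geq0$, for each $j\geq0$. Here almost all coordinates are the
empty partition.

{\rm(b)} For a given series of groups, the set of labels of the cuspidal
unipotent modules depends only on~$e$.

{\rm(c)} The cuspidal supports of the unipotent simple $kG_n$-modules involve
only linear factors $\GL_1$ and $\GL_e$ if and only if $n<e\ell$.
\end{cor}

\begin{proof}
Parts (a) and (b) are immediate from Theorem~\ref{main}, and so is the
sufficiency of $n<e\ell$ in~(c). Let $n\geq e\ell$, and let $\ka$ be a symbol of
rank~$0$. If $e=1$, consider $\ka+(1^n)$. If $e>1$, consider a symbol lying
$n-e\ell$ steps from $\ka+(1^\ell)$. In both cases $\theta^{(j)}\neq\emptyset$ for
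some $j>0$.
\end{proof}

Part (c) gives the exact range in which the formula of \cite{No} is valid.

\begin{xmpl}
(a) Let $G_n=\GU_{2n}(3)$ and $\ell=7$, so that $e=3$. The layers of the empty
partition are intervals of length~$3$, and $\emptyset+\theta$ is the partition
obtained from $\theta^{[3]}$ by doubling all parts. For $\theta=(1^7)$ we have
$\theta^{(0)}=\emptyset$ and $\theta^{(1)}=(1)$. So the module $X_{(2^{21})}$ of
$\GU_{42}(3)$ has the Levi subgroup $\GL_{21}(9)$ in its cuspidal support, and not
$\GL_3(9)^7$.

(b) Let $G_n$ be unitary and $e=1$. Then $\ka$ is cuspidal if and only if
$\ka_t-\ka_{t+1}\leq1$ for all~$t$, and $\ka+\theta$ has parts
$\ka_t+2\theta_t$. For $\GU_4(q)$, the module $X_{(2^2)}$ thus lies in the
principal series if $\ell$ is odd, and in the series of $(\GL_2(q^2),C_2)$ if
$\ell=2$.
\end{xmpl}

\begin{rem}
Theorem~\ref{main}(a) also gives the series of $G^\circ=\SO^\pm_{2n}(q)$, up to
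conjugacy in $G=\Or^\pm_{2n}(q)$. Indeed, suppose that $X_\la\leq R_L^G(V)$ with
$(L,V)$ cuspidal. Put $L^\circ=L\cap G^\circ$, and let $V^\circ$ be a simple
summand of the restriction of $V$ to~$L^\circ$. Then $V^\circ$ is cuspidal, and
the restriction of $R_L^G(V)$ to $G^\circ$ is a sum of $G$-conjugates of
$R_{L^\circ}^{G^\circ}(V^\circ)$. So every simple summand of the restriction of
$X_\la$ lies in the series of a $G$-conjugate of $(L^\circ,V^\circ)$.
\end{rem}

\end{document}
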